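\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\wto}{\rightharpoonup}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

\title[Bergman kernel of the smooth worm]{Singularities of the Bergman kernel and projection on the smooth Diederich--Forn\ae ss worm domain}
\author{Claude}
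\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the Bergman kernel of the smoothly bounded worm domain, to arbitrary Sobolev order, for every winding $2\mu$ and every choice of the caps. The terms of order $m$ behave at the critical annulus like $z_1^{m\nu-1+ik/2}$, with $\nu=\pi/(2\mu)$ and $k\in\bbZ$, times the $m$-th power of an explicit slowly varying factor. This factor is produced by the caps and does not appear in the non-smooth models. The Bergman projection $\cP f$ of any smooth function has a similar expansion. It follows that $\cP f$ is smooth exactly when $f$ is orthogonal to a countable family of holomorphic functions. Otherwise the Sobolev exponent of $\cP f$ is an integer multiple of $\nu$, and every positive multiple occurs.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the Bergman kernel $K$ and the Bergman projection $\cP$ of the domain
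\[
\cW=\big\{(z_1,z_2)\in\bbC\times\bbC^*:\ |z_1-e^{it}|^2<1-\eta(t)\big\},\qquad t=\log|z_2|^2 .
\]
Here $\mu>0$, and $\eta\ge0$ is any smooth, even, convex function with zero set $[-\mu,\mu]$. This is the worm domain of Diederich and Forn\ae ss \cite{DF}. It is smoothly bounded and pseudoconvex, and its weakly pseudoconvex points form the \emph{critical annulus} $\cA=\{z_1=0,\ |t|\le\mu\}$. The parts of $\cW$ where $|t|>\mu$ are called the \emph{caps}. We set $\nu=\pi/(2\mu)$.

Kiselman \cite{Ki} discovered that, when the caps are cut off, the projection of a smooth function may contain non-integral powers of $z_1$. Barrett \cite{Ba} found the exponent $\nu-1$ in the kernel of the model domain $\{\operatorname{Re}(z_1e^{-it})>0,\ |t|<\mu\}$. He deduced by scaling that $\cP$ does not preserve the Sobolev space $W^s(\cW)$ when $s\ge\nu$. Christ \cite{Ch1} then proved that $\cP$ does not preserve $C^\infty(\overline\cW)$, so that Condition $R$ fails. His proof is by contradiction, and it does not say which functions have a singular projection, or what the singularity is. Chen \cite{Che} and Ligocka \cite{Li2} showed that $K$ is not smooth up to the boundary off the diagonal. For positive results at small $s$ we refer to \cite{BS,BC,Liu}.

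Asymptotic formulas for the kernel have been obtained on substitutes for $\cW$. Krantz and Peloso \cite{KP} treated the non-smooth models. Krantz, Peloso and Stoppato \cite{KPS1} treated the unbounded worm, which corresponds to $\eta\equiv0$; see also \cite{KMPS}. The final sections of \cite{KPS1,KPS2} single out the smooth worm as the goal of this line of work. To our knowledge, not even the leading term of its kernel at $\cA$ has been determined before.

\medskip
We need some notation. As in \cite{KPS1}, the functions
\[
L(z)=\log(z_1e^{-it})+it,\qquad E_\alpha=e^{\alpha L},\qquad Z=z_2E_{i/2}
\]
are holomorphic on $\cW$, and $E_\alpha$ is a branch of $z_1^\alpha$. If $\theta=\arg(z_1e^{-it})\in(-\frac\pi2,\frac\pi2)$, then $|Z|=e^{-\theta/2}$. Hence $Z$ takes its values in $\bA=\{e^{-\pi/4}<|\zeta|<e^{\pi/4}\}$. For $0<r\le1$ let $\lambda(r)$ be the positive solution of $\eta(\lambda)=r$, and put
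\begin{equation}\label{Lambda}
\Lambda(r)=\exp\int_r^1\Big(\nu-\frac{\pi}{2\lambda(\varrho)}\Big)\frac{d\varrho}{\varrho},
\qquad
\kappa_m=(-1)^{m+1}\frac{m\nu^2}{\pi}.
\end{equation}
We write $z\to\cA$ to mean that $z\in\cW$ and $z_1\to0$, with $|t|\le\mu'$ for some fixed $\mu'<\mu$. Tangential approach is allowed.

\begin{Thm}\label{T1}
There are holomorphic functions $U_{m,k}$ on $\cW$, for $m\in\bbZ\setminus\{0\}$ and $k\in\bbZ$, with the following properties.
\begin{itemize}
\item[(i)] Let $\sigma=m\nu+ik/2$, and let $N\ge0$ be an integer with $N+1>m\nu$. Then, as $z\to\cA$,
\[
(-\p_{z_1})^NU_{m,k}(z)=\Gamma(N+1-\sigma)\,\Lambda(|z_1|)^m\,E_{\sigma-N-1}(z)\,z_2^{k-1}\,(1+o(1)).
\]
\item[(ii)] For every $M\ge0$ and $w\in\cW$,
\[
K(z,w)=\sum_{m=1}^M\frac{\kappa_m}{\pi^2}\sum_{k\in\bbZ}U_{m,k}(z)\,\overline{U_{-m,k}(w)}+K_M(z,w).
\]
The $m$-th series converges in $W^s(\cW)$ for all $s<m\nu$, and $K_M(\cdot,w)\in W^s(\cW)$ for all $s<(M+1)\nu$.
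\end{itemize}
\end{Thm}

When both points are close to $\cA$, the leading term is completely explicit.

\begin{Thm}\label{T2}
Let $N\ge0$ be an integer with $N+1>\nu$. Let $z\to\cA$ and $w\to\cA$ in such a way that $z_1/w_1\to0$ and $Z(w)$ stays in a compact subset of $\bA$. Then
\[
(-\p_{z_1})^NK(z,w)=\frac{\Lambda(|z_1|)}{\Lambda(|w_1|)}\,
\frac{E_{\nu-N-1}(z)\,\overline{E_{-\nu-1}(w)}}{z_2\overline w_2}\,
\Big(g_N\big(Z(z)\overline{Z(w)}\big)+o(1)\Big),
\]
where
\[
g_N(\zeta)=\frac{\nu^2}{\pi^3}\sum_{k\in\bbZ}\Gamma\Big(N+1-\nu-\frac{ik}2\Big)\Gamma\Big(1+\nu+\frac{ik}2\Big)\zeta^k .
\]
\end{Thm}

For $\mu>\pi/2$ one may take $N=0$, and then
\[
g_0(\zeta)=\frac{\nu^2}{\pi^2}\sum_{k\in\bbZ}\frac{\nu+ik/2}{\sin\pi(\nu+ik/2)}\,\zeta^k .
\]
Although $\eta$ is flat at $\pm\mu$, the caps affect the leading term. The factor $\Lambda$ is bounded if and only if $\log\eta$ is integrable to the right of $\mu$ (Lemma \ref{basic}). Only in this case does the power law of the model hold on the smooth worm. For instance, with $x=\log(1/r)$, a direct integration gives
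\[
\Lambda(r)\sim
\begin{cases}
C\,x^{\nu/\mu}&\text{if }\eta(\mu+\tau)=e^{-1/\tau}\text{ for small }\tau>0,\\[2pt]
C\,x^{-\nu/\mu^2}e^{2\nu\sqrt x/\mu}&\text{if }\eta(\mu+\tau)=e^{-1/\tau^2}\text{ for small }\tau>0.
\end{cases}
\]

Our last theorem describes exactly how Condition $R$ fails. For $m\ge1$ the function $U_{-m,k}$ is not square integrable, so we pair it with $f\in C^\infty(\overline\cW)$ by
\[
(f,U_{-m,k})=\lim_{r\uparrow1}\int_{\{|z_1-e^{it}|^2<r(1-\eta(t))\}}f\,\overline{U_{-m,k}}\,dV .
\]

\begin{Thm}\label{T3}
Let $f\in C^\infty(\overline\cW)$. The numbers $(f,U_{-m,k})$, $m\ge1$, exist and are rapidly decreasing in $k$. For every $M\ge0$,
\begin{equation}\label{expPf}
\cP f-\sum_{m=1}^M\frac{\kappa_m}{\pi^2}\sum_{k\in\bbZ}(f,U_{-m,k})\,U_{m,k}\in W^s(\cW)\qquad\text{for all }s<(M+1)\nu .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $\cP f\in C^\infty(\overline\cW)$ if and only if $(f,U_{-m,k})=0$ for all $m\ge1$ and all $k$.
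\item[(ii)] Otherwise, let $m\ge1$ be the least index such that $(f,U_{-m,k})\ne0$ for some $k$. Then $\cP f\in W^s(\cW)$ if and only if $s<m\nu$. For each integer $N>m\nu-1$, as $z\to\cA$,
\[
(-\p_{z_1})^N\cP f(z)=\Lambda(|z_1|)^m\,\frac{E_{m\nu-N-1}(z)}{z_2}\,\big(G(Z(z))+o(1)\big),
\]
where $G\not\equiv0$ is holomorphic on $\bA$ and smooth on $\overline\bA$.
\item[(iii)] Given $m\ge1$ and $N>m\nu-1$, every such function $G$ arises from some $f$.
\end{itemize}
\end{Thm}

In particular, $K(\cdot,w)\notin W^\nu(\cW)$ for all $w$ outside a proper analytic subset of $\cW$.

\medskip
The method is as follows. After the usual Fourier decomposition in $z_2$, we expand functions in Taylor series on the discs that form the fibers of $\cW$. If $n$ is the Taylor index and $x=\log n$, the Cauchy--Riemann equation becomes a difference version of $\p_t+i\p_x$. An exact energy identity confines the problem to the region $|t|<\lambda(e^{-x})$, which is a strip of slowly varying width.

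Several ingredients come from elsewhere. The integral in \eqref{Lambda} is the one in the distortion theorems of Ahlfors and Warschawski for such strips \cite{Wa}. The energy identity is of Morrey--Kohn--H\"ormander type. That the exceptional exponents come from a Dirichlet problem on $[-\mu,\mu]$ is an insight of Christ \cite{Ch1,Ch2}. The expansion is modelled on Kondrat'ev's theory of conical points \cite{Kon}. In Section \ref{S3} we combine a compactness argument in the manner of Simon \cite{Si} with an asymptotic integration in the manner of Levinson \cite{Le}.

\section{Basic facts about $\cW$ and $\Lambda$}

Let $\mu_1=\lambda(1)$ and $I=(-\mu_1,\mu_1)$. On $I$ we set
\[
R=\sqrt{1-\eta},\qquad b=1/R,\qquad \beta=R'/R .
\]
The fiber of $\cW$ over $z_2$ is the disc with center $e^{it}$ and radius $R(t)$. We also set $\kk=1+|k|$ and
\[
\Theta(r)=r^\nu\Lambda(r),\qquad \Theta_j=\Theta(e^{-j}),\qquad
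\ell(r)=\int_I\min\Big\{r\eta,\frac1{r\eta}\Big\}\,dt .
\]
Constants $C,c>0$ may depend on $\eta$ and on parameters such as $m,N,s,\mu'$. They do not depend on $k$, unless $k$ is said to be fixed.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] We have $e^{-\nu}\le\Theta_{j+1}/\Theta_j\le e^{-\pi/(2\mu_1)}$, and this ratio tends to $e^{-\nu}$. For every $\eps>0$,
\[
\Lambda(r')/\Lambda(r)\le C_\eps\max\{r/r',r'/r\}^\eps .
\]
Also $\Lambda(r')/\Lambda(r)\to1$ if $r,r'\to0$ while remaining comparable.
\item[(ii)] We have $\Lambda\ge1$, and $\Lambda$ is bounded if and only if $\log\eta\in L^1(\mu,\mu_1)$.
\item[(iii)] We have $\sum_{j\ge0}\ell(e^j)<\infty$. For $n\ge3$, each of
\[
\int_I\big|R^{2n}-\mathbf 1_{\{n\eta<1\}}\big|\,dt,\qquad n\int_I\eta R^{n-2}\,dt,\qquad
n\Big(\lambda\big(\tfrac1{n-1}\big)-\lambda\big(\tfrac1n\big)\Big)
\]
is at most $C\ell(n)$.
\end{itemize}
\end{lem}

\begin{proof}
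Part (i) holds because $\mu<\lambda\le\mu_1$ and $\lambda(r)\to\mu$ as $r\to0$. For (ii), the quantity $\nu-\pi/(2\lambda)$ is comparable to $\lambda-\mu$, and Fubini's theorem gives
\[
\int_0^1(\lambda(r)-\mu)\,\frac{dr}r=\int_\mu^{\mu_1}\log\frac1\eta\,dt .
\]
In (iii), the sum $\sum_j\min\{e^j\eta,(e^j\eta)^{-1}\}$ is bounded uniformly in $\eta$. The first two estimates hold already for the integrands, since $1-n\eta\le(1-\eta)^n\le e^{-n\eta}$. Finally, $\lambda$ is concave. So the third quantity is at most $C(\lambda(\frac1n)-\lambda(\frac1{2n}))\le C|\{\frac12\le n\eta\le1\}|\le C\ell(n)$.
\end{proof}

We shall use one known fact about Sobolev spaces; see \cite{Li1} and \cite[Theorem 4.2]{JK}. If $s\ge0$ and $N>s$ is an integer, then harmonic functions $U$ on a smoothly bounded domain satisfy
\begin{equation}\label{JK}
\|U\|_{W^s}\simeq\sum_{|\alpha|\le N}\big\|\operatorname{dist}(\cdot,\text{boundary})^{N-s}\,\p^\alpha U\big\|_{L^2}.
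\end{equation}
(One passes from one value of $N$ to another by Hardy's inequality and interior estimates.)

\section{Reduction to one variable}

We say that a function on $\cW$ has \emph{mode} $k$ if it has the form $z_2^{k-1}F(z_1,t)$. The space $L^2(\cW)$ is the orthogonal sum of its modes, and $\cP$ preserves each of them. Let $z_2^{k-1}F$ be the component of mode $k$ of a function $f$. Its \emph{coefficient sequence} $f^{(k)}$ is given by
\[
f^{(k)}_n(t)=\frac n\pi\,R\,e^{kt/2+it}\int_{|v|<1}F\big(e^{it}(1-Rv),t\big)\,\bar v^{\,n-1}\,dA(v),\qquad n\ge1,\ t\in I .
\]
A function $U=z_2^{k-1}F$ that is holomorphic in $z_1$ is recovered from its coefficient sequence $u$ by
\begin{equation}\label{taylor}
F(z_1,t)=e^{-kt/2-it}\sum_{n\ge1}R^{-n}u_n(t)\,(1-z_1e^{-it})^{n-1}.
\end{equation}
Let $\cH$ be the Hilbert space of sequences $p=(p_n)_{n\ge1}$ of functions on $I$, with
\[
\la p,q\ra=\sum_n\frac1n\int_Ip_n\bar q_n\,dt .
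\]
We always put $p_0=0$. For integers $j\ge0$ we write
\[
\|p\|_j^2=\sum_{e^j\le n<e^{j+1}}\frac1n\int_I|p_n|^2\,dt,
\]
and we call $p$ \emph{tempered} if $\|p\|_j$ grows at most exponentially in $j$.

For $f,U\in L^2(\cW)$, with $U$ as in \eqref{taylor}, polar coordinates give
\begin{equation}\label{pair}
(f,U)=\int_\cW f\,\overline U\,dV=\pi^2\la f^{(k)},u\ra .
\end{equation}
If $f\in C^\infty(\overline\cW)$, integration by parts in $\arg v$ and $\arg z_2$ shows that
\begin{equation}\label{rapid}
|f^{(k)}_n(t)|\le C_{f,q}\,(n\kk)^{-q}\qquad\text{for every }q.
\end{equation}
The same bound holds, uniformly in $r$, when the integral in $v$ is restricted to $|v|^2<r$. For smooth $f$ and tempered $u$, the limit defining $(f,U)$ therefore exists and equals $\pi^2\la f^{(k)},u\ra$.

We now introduce an operator and its formal adjoint in $\cH$:
\begin{align*}
(Tp)_n&=p_n'-\big(\tfrac k2+n\beta\big)p_n+in\,(b\,p_{n+1}-p_n),\\
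(T^*p)_n&=-p_n'-\big(\tfrac k2+n\beta\big)p_n+in\,(p_n-b\,p_{n-1}).
\end{align*}
Let $T_0$ and $T_0^*$ be the same operators with $b=1$ and $\beta=0$. Then
\begin{equation}\label{conj}
T(R^np_n)=\big(R^n(T_0p)_n\big),\qquad T^*(R^{-n}p_n)=\big(R^{-n}(T_0^*p)_n\big).
\end{equation}
For a numerical sequence $\chi$ we have
\begin{equation}\label{comm}
\begin{aligned}
(T\chi p)_n&=\chi_n(Tp)_n+inb\,(\chi_{n+1}-\chi_n)\,p_{n+1},\\
(T^*\chi p)_n&=\chi_n(T^*p)_n+inb\,(\chi_n-\chi_{n-1})\,p_{n-1}.
\end{aligned}
\end{equation}

\begin{lem}\label{hol}
A tempered sequence $u$ defines a holomorphic function on $\cW$ through \eqref{taylor} if and only if $Tu=0$ in the sense of distributions.
\end{lem}

\begin{proof}
The series converges locally in $L^2$, and $z_2^{k-1}F$ is holomorphic if and only if $\p_tF=0$. Differentiating termwise and using \eqref{conj}, we find that $\p_tF$ is given by \eqref{taylor} with $Tu$ in place of $u$.
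\end{proof}

Let $\cD$ be the space of sequences with finitely many nonzero entries, each in $C_0^\infty(I)$. The parameter $k$ does not appear in the last two terms of the following identity.

\begin{prop}\label{energy}
For $p\in\cD$,
\[
\|T^*p\|^2=\|Tp\|^2+\int_I\sum_{n\ge0}\big|b\,p_{n+1}-(1-2i\beta)p_n\big|^2dt+\int_Ib^2(\eta+\eta'')\sum_n|p_n|^2dt .
\]
\end{prop}

\begin{proof}
Put $(Dp)_n=np_n$ and $(Bp)_n=np_{n+1}$, so that $(B^*p)_n=np_{n-1}$. Then $[D,B]=-B$, $[D,B^*]=B^*$ and $[B,B^*]=2D$. We have $T=\p_t-S$, where $S=\frac k2+(\beta+i)D-ibB$. Since $b'=-b\beta$,
\[
[T,T^*]=[S,S^*]-S'-(S^*)'=2(b^2-\beta')D-b(1-2i\beta)B^*-b(1+2i\beta)B .
\]
From $\beta=-\eta'b^2/2$ and $b^2=1+b^2\eta$ we get
\[
2(b^2-\beta')=b^2+|1-2i\beta|^2+b^2(\eta+\eta'').
\]
Insert this in $\|T^*p\|^2-\|Tp\|^2=\la[T,T^*]p,p\ra$ and complete the square.
\end{proof}

Write $|p(t)|^2=\sum_n|p_n(t)|^2/n$. Since $T-T^*=2\p_t-(S-S^*)$ and $S-S^*$ is skew-symmetric, the derivative of $|p(t)|$ is at most $\frac12|(T-T^*)p(t)|$ in absolute value. Proposition \ref{energy}, the Poincar\'e inequality on $I$, and the relation $b^2=1+b^2\eta$ now give
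\begin{equation}\label{poinc}
\Big\|\frac d{dt}|p(t)|\Big\|_{L^2(I)}\le\|T^*p\|,\qquad \|p\|\le\|bp\|\le C\|T^*p\| .
\end{equation}
Let $\cV\subset\cH$ be the completion of $\cD$ in the norm $\|T^*p\|$. Proposition \ref{energy} and \eqref{poinc} extend to $\cV$. By \eqref{comm}, $\cV$ is stable under multiplication by finitely supported numerical sequences. The subspace $T^*\cV$ is closed, and its orthogonal complement is $\{a\in\cH:Ta=0\}$. In view of \eqref{pair} and Lemma \ref{hol}, we have proved the following.

\begin{cor}\label{dec}
Every $f\in\cH$ has a unique decomposition
\[
f=a+T^*\psi,\qquad Ta=0,\quad a\in\cH,\quad\psi\in\cV,
\]
and $\|a\|+\|b\psi\|\le C\|f\|$. Writing $a=a(f)$, we have $(\cP f)^{(k)}=a(f^{(k)})$ for all $f\in L^2(\cW)$.
\end{cor}

\section{Asymptotics for the reduced problem}\label{S3}

In this section $f$ denotes an element of $\cH$, and $a,\psi$ are as in Corollary \ref{dec}. We set
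\[
y_j=\|a\|_j+\|b\psi\|_j,\qquad\text{so that}\quad y_j\le C\|f\| .
\]
To compare sequences with functions on the strip $\bS=\bbR\times(-\mu,\mu)$, we define
\[
p^{[j]}(x,t)=n^{ik/2}p_n(t)\quad\text{with }n=\lfloor e^{j+x}\rfloor,
\qquad
\varphi^{\la j\ra}_n(t)=n^{-ik/2}\varphi(\log n-j,t).
\]
The symbol $\wto$ denotes weak convergence in $L^2$ on bounded subsets of $\bS$. Let $\varphi\in C_0^\infty(\bS)$. If $p^{[j]}\wto P$, then $\la p,\varphi^{\la j\ra}\ra\to\iint P\bar\varphi$. Moreover, Taylor's formula gives
\begin{equation}\label{test}
\begin{aligned}
T\varphi^{\la j\ra}&=\big((\p_t+i\p_x)\varphi\big)^{\la j\ra}+O(\kk^2e^{-j}),\\
T^*\varphi^{\la j\ra}&=\big((-\p_t+i\p_x)\varphi\big)^{\la j\ra}+O(\kk^2e^{-j}).
\end{aligned}
\end{equation}

\begin{lem}\label{blow}
Let $m\ge0$ be an integer. Consider a sequence of triples $(k,j,f)$ such that $\kk^2e^{-j}\to0$ and, for each fixed $l\in\bbZ$,
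\[
\|f\|_{j+l}\to0,\qquad \limsup y_{j+l}\le Ce^{-m\nu l+\nu|l|/2}.
\]
Then there is $\alpha\in\bbC$ such that, along a subsequence,
\[
\psi^{[j]}\wto\Psi=\alpha e^{-m\nu x}\sin\big(m\nu(t+\mu)\big),\qquad a^{[j]}\wto(\p_t-i\p_x)\Psi .
\]
If $\Psi=0$, then $y_j\to0$ along this subsequence.
\end{lem}

\begin{proof}
Pass to a subsequence along which $\psi^{[j]}\wto\Psi$ and $a^{[j]}\wto a_\infty$. Testing $f=a+T^*\psi$ and $Ta=0$ against $\varphi^{\la j\ra}$, we obtain $a_\infty=(\p_t-i\p_x)\Psi$ and $(\p_t+i\p_x)a_\infty=0$. Thus $\Psi$ is harmonic.

Let $\chi\in C_0^\infty(\bbR)$ be real, and put $\chi_n=\chi(\log n-j)$ and $p=\chi\psi$. By \eqref{comm}, $\|T^*p\|$ is bounded. Hence so is $\|Tp\|$, and therefore $\chi\Psi\in W^1(\bS)$. By \eqref{poinc}, the functions $|p(t)|$ are uniformly H\"older continuous of order $\frac12$. By Proposition \ref{energy},
\[
\int_Ib^2\eta\,|p(t)|^2dt\le Ce^{-j}.
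\]
So $|p(t)|\to0$ uniformly for $|t|\ge\mu$, and we conclude that
\begin{equation}\label{caps}
\int_{|t|>\mu}b^2|p(t)|^2dt\to0,\qquad |p(t)|\le C(\mu-|t|)^{1/2}+o(1)\quad\text{for }|t|\le\mu .
\end{equation}
It follows that $\Psi$ has zero trace on $\p\bS$. For $q\ge1$, its coefficient with respect to $\sin(q\nu(t+\mu))$ is then a combination of $e^{q\nu x}$ and $e^{-q\nu x}$. The growth hypothesis leaves only the exponential $e^{-m\nu x}$. This gives the form of $\Psi$.

Suppose now that $\Psi=0$. Let $\|\cdot\|_\circ$ be the norm of $\cH$ with $t$ restricted to $(-\mu,\mu)$, where $b=1$ and $\beta=0$. We claim that $\|p\|_\circ\to0$. Proposition \ref{energy} gives $\|p_{\cdot+1}-p\|_\circ\le Ce^{-j/2}$. For $\tilde p_n=n^{ik/2}p_n$ and $|t|<\mu$ we have
\begin{align*}
in^{1-ik/2}(\tilde p_{n+1}-\tilde p_{n-1})={}&((T+T^*)p)_n-\tfrac k2(p_{n+1}-2p_n+p_{n-1})\\
&+O(\kk^2e^{-j})\big(|p_{n+1}|+|p_{n-1}|\big).
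\end{align*}
The right-hand side is bounded in $\|\cdot\|_\circ$. Therefore
\[
\|\tilde p_{\cdot+2}-\tilde p\|_\circ\le Ce^{-j},\qquad \|\tilde p_{\cdot+1}-\tilde p\|_\circ\to0 .
\]
Fix a small $\eps>0$. Let $P_n$ be the average of the $\tilde p_{n'}$, with weights given by a fixed smooth bump function of $(n'-n)/(\eps e^j)$. The last two estimates yield $\|\tilde p-P\|_\circ\le C\eps+o(1)$.

Each $P_n(t)$ is the inner product of $p(t)$ with a sequence $\varphi^{\la j\ra}$, where $\varphi$ is independent of $t$ and ranges in a bounded subset of $C_0^\infty(\bbR)$. We have $p'=Tp+Sp$, and $S^*\varphi^{\la j\ra}$ is bounded on $|t|<\mu$ by \eqref{test}. So the functions $P_n$ are bounded in $W^1(-\mu,\mu)$. Since $\Psi=0$, they tend weakly to $0$ for any choice of $n=n(j)$. Hence they tend to $0$ uniformly in $t$ and $n$. This proves the claim, because $\eps$ is arbitrary.

Together with \eqref{caps}, the claim gives $\|b\psi\|_{j+l}\to0$ for every $l$. Finally, $\la a,T^*(\chi^2\psi)\ra=0$ and \eqref{comm} imply
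\[
\|\chi a\|^2\le C\sum_{|l|\le C}\|a\|_{j+l}\big(\|f\|_{j+l}+\|b\psi\|_{j+l}\big)\to0 .\qedhere
\]
\end{proof}

Next we construct approximate growing solutions that take the caps into account. Fix $m\ge1$, and fix $\vartheta\in C_0^\infty(-\mu,\mu)$ with integral $1$. Set
\[
s_n=\frac{m\pi}{2\lambda(1/n)},\qquad Q_n=\Theta(1/n)^{-m}n^{-ik/2},\qquad d_n=\int_IR^{2n}e^{-2is_n\tau}d\tau,
\]
\[
\Phi_n(t)=e^{is_nt}\int_t^{\mu_1}\big(R(\tau)^{2n}e^{-2is_n\tau}-d_n\vartheta(\tau)\big)\,d\tau,
\]
\[
h_n=Q_nR^ne^{-is_nt},\qquad \phi_n=Q_nR^{-n}\Phi_n .
\]

\begin{lem}\label{quasi}
For $n\ge3\kk$ we have $|\phi_n|\le C|Q_n|R^n$ and
\[
|(Th)_n|+|(T^*\phi)_n-h_n|\le C|Q_n|\big(\ell(n)+\kk^2/n\big).
\]
\end{lem}

\begin{proof}
By Lemma \ref{basic}(iii), $|s_{n\pm1}-s_n|\le C\ell(n)/n$. Since
\[
Q_n=\exp\int_1^n\Big(\frac{m\pi}{2\lambda(1/r)}-\frac{ik}2\Big)\frac{dr}r,
\]
we get $\pm n(Q_{n\pm1}/Q_n-1)=s_n-ik/2+O(\kk^2/n)$. The estimate for $Th$ now follows from \eqref{conj}.

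The integral of $e^{-2is_n\tau}$ over $|\tau|<\lambda(1/n)$ vanishes. Hence Lemma \ref{basic}(iii) gives $|d_n|\le C\ell(n)$, and also $|d_n-d_{n-1}|\le C\ell(n)/n$. The integrand in $\Phi_n$ has mean zero on $I$, so for $t\le0$ we may replace $\int_t^{\mu_1}$ by $-\int_{-\mu_1}^t$. In either case $R(\tau)\le R(t)$ on the range of integration. Therefore $|\Phi_n|\le CR^{2n}$ and
\[
n|\Phi_n-\Phi_{n-1}|\le C\ell(n)R^n+nR^n\int_I\eta R^{n-2}d\tau\le C\ell(n)R^n .
\]
Finally, $-\Phi_n'+is_n\Phi_n=R^{2n}e^{-is_nt}-d_n\vartheta e^{is_nt}$. Thus
\[
(T_0^*(Q\Phi))_n=Q_n\Big(R^{2n}e^{-is_nt}+O\big(|d_n\vartheta|+\kk^2n^{-1}|\Phi_n|+n|\Phi_n-\Phi_{n-1}|\big)\Big).
\]
We multiply by $R^{-n}$ and apply \eqref{conj}.
\end{proof}

Fix a smooth function $\xi:\bbR\to[0,1]$ equal to $1$ for $x\le0$ and to $0$ for $x\ge1$, and put $\xi^j_n=\xi(\log n-j)$. For $j\ge2+\log\kk$ we define the \emph{flux}
\[
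c_j=i\sum_n(\xi^j_n-\xi^j_{n-1})\int_Ib\,\big(a_n\bar\phi_{n-1}-\psi_{n-1}\bar h_n\big)\,dt .
\]
We also set
\[
Y_j=\Theta_j^{-m}y_j,\qquad X_j=\Theta_j^{-m}\|f\|_j,\qquad \eps_j=\ell(e^j)+\kk^2e^{-j}.
\]

\begin{lem}\label{flux}
We have $|c_j|\le C(Y_{j-1}+Y_j+Y_{j+1})$. For $J\le j$,
\begin{equation}\label{fluxid}
c_j-c_J=\la f,(\xi^j-\xi^J)h\ra+O\Big(\sum_{l=J}^j\eps_lY_l\Big),
\end{equation}
and the first term on the right is $O(\sum_{l=J}^jX_l)$. In the situation of Lemma \ref{blow}, with $m\ge1$,
\begin{equation}\label{fluxlim}
\Theta_j^mc_j\to-2\mu\,i^{-m}\alpha,\qquad a^{[j]}\wto\kappa_m\big(\lim\Theta_j^mc_j\big)\,e^{-m\nu(x-it)} .
\end{equation}
\end{lem}

\begin{proof}
The first bound is immediate. Let $\chi=\xi^j-\xi^J$. We have $\phi_n=O(R^n)$ and $R^2\le C(\mu_1-|t|)$, so cutting off near $\pm\mu_1$ shows that $\chi\phi\in\cV$. The identities $\la a,T^*(\chi\phi)\ra=0$ and $\la T^*\psi,\chi h\ra=\la\psi,T(\chi h)\ra$ become, by \eqref{comm},
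\begin{align*}
i\sum_n(\chi_n-\chi_{n-1})\int_Ib\,a_n\bar\phi_{n-1}&=\la a,\chi T^*\phi\ra,\\
-i\sum_n(\chi_n-\chi_{n-1})\int_Ib\,\psi_{n-1}\bar h_n&=\la f-a,\chi h\ra-\la\psi,\chi Th\ra .
\end{align*}
Adding them and using Lemma \ref{quasi}, we obtain \eqref{fluxid}.

For the last assertion put $s=m\nu$, so that $s\mu=m\pi/2$. The functions $\Theta_j^m(bh_{\cdot+1})^{[j]}$ and $\Theta_j^m(b\phi_{\cdot-1})^{[j]}$ converge pointwise, and boundedly for bounded $x$. Their limits are $0$ for $|t|>\mu$. On $\bS$ the limits are
\[
h_\infty=e^{sx-ist},\qquad \phi_\infty=e^{sx}\,\frac{e^{-ist}-(-1)^me^{ist}}{2is}.
\]
Moreover $a_\infty=(\p_t-i\p_x)\Psi=\alpha s\,i^me^{-sx+ist}$. For every $x$ we find
\[
\int_{-\mu}^\mu a_\infty\bar\phi_\infty\,dt=-\int_{-\mu}^\mu\Psi\,\bar h_\infty\,dt=\mu\,i^{-m-1}\alpha .
\]
Since $\int\xi'=-1$, the limit of $\Theta_j^mc_j$ is $-2\mu i^{-m}\alpha$. The second formula in \eqref{fluxlim} follows, because $\kappa_m=(-1)^{m+1}s/(2\mu)$.
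\end{proof}

From now on $\delta=\nu/2$. We also allow $m=0$, in which case we set $c_j=0$.

\begin{lem}\label{key}
For each $m\ge0$ there are constants $A,C$ such that, for all $k$, all $f$, and all $j\ge j_0:=\lceil A+2\log\kk\rceil$,
\[
Y_j\le C|c_j|+\sup_{l\ge0}e^{-\delta|l-j|}\big(\tfrac12Y_l+CX_l\big).
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $A,C\to\infty$, which we normalize by $y_j=1$. They satisfy $\kk^2e^{-j}\to0$, $\Theta_j^mc_j\to0$, $\|f\|_{j+l}\to0$, and
\[
y_{j+l}\le2e^{\delta|l|}(\Theta_{j+l}/\Theta_j)^m\longrightarrow2e^{\delta|l|-m\nu l}.
\]
So Lemma \ref{blow} applies. The limit $\Psi$ is zero: this is trivial for $m=0$, and follows from \eqref{fluxlim} for $m\ge1$. Hence $y_j\to0$ along a subsequence, a contradiction.
\end{proof}

We are free to enlarge $A$. By Lemma \ref{basic}(iii), this makes $\sum_{l\ge j_0}\eps_l$ as small as we wish, uniformly in $k$.

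Let $\cS$ be the space of those $f\in\cH$ for which
\[
[f]_m=\sum_{j\ge0}\Theta_j^{-m}\|f\|_j<\infty\qquad\text{for every }m .
\]

\begin{prop}\label{main}
There are subspaces $\cS=\cS_1\supset\cS_2\supset\cdots$, and linear functionals $c^m=\lim_jc_j$ on $\cS_m$, such that $\cS_{m+1}=\ker c^m$. For $f\in\cS_m$ and $J\ge j_0$,
\begin{gather}
|c^m(f)|+\sup_jY_j\le C\big([f]_m+\Theta_{j_0}^{-m}\|f\|\big)\le C\kk^{2m\nu}[f]_m,\label{bound}\\
c^m(f)=c_J+\la f,(1-\xi^J)h\ra+O\Big(\sum_{l\ge J}\eps_lY_l\Big),\label{formula}\\
\Theta_j^{-m}a^{[j]}\wto\kappa_m\,c^m(f)\,e^{-m\nu(x-it)}\qquad\text{as }j\to\infty.\label{weak}
\end{gather}
\end{prop}

\begin{proof}
Let $\omega_j>0$ be weights with $\omega_j\le e^{\delta|l-j|}\omega_l$ for all $j,l$. If $\Sigma=\sup_j\omega_jY_j$ is finite, then Lemma \ref{key} gives
\begin{equation}\label{star}
\Sigma\le C\Big(\max_{j<j_0}\omega_jY_j+\sup_{j\ge j_0}\omega_j|c_j|+\sup_j\omega_jX_j\Big).
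\end{equation}
We argue by induction on $m$, carrying along the qualitative bound
\begin{equation}\label{apriori}
Y_j=O(e^{\delta j})\qquad\text{for each }f\in\cS_m .
\end{equation}

\emph{Step 1: \eqref{apriori} implies \eqref{bound}--\eqref{weak}.} Let $m\ge1$ and $\mathcal B=[f]_m+\Theta_{j_0}^{-m}\|f\|$. Since $y_j\le C\|f\|$, we have $Y_j\le C\mathcal B$ for $j\le j_0+1$, and so $|c_{j_0}|\le C\mathcal B$. Take $\omega_j=\min\{1,e^{-\delta(j-J')}\}$, with $J'$ large. Then $\Sigma<\infty$ by \eqref{apriori}. The weights are nonincreasing, so \eqref{fluxid} gives
\[
\omega_j|c_j|\le C\mathcal B+C\,\Sigma\sum_{l\ge j_0}\eps_l .
\]
For $A$ large the last term can be absorbed in \eqref{star}. We obtain $\Sigma\le C\mathcal B$, and letting $J'\to\infty$ we find $\sup_jY_j\le C\mathcal B$.

Now \eqref{fluxid} shows that $c_j$ converges and that \eqref{formula} holds. Since $\Theta_{j_0}^{-m}\le e^{m\nu j_0}$, we also have \eqref{bound}. Finally, apply Lemma \ref{blow} and \eqref{fluxlim} to the triples $(k,j,\Theta_j^{-m}f)$. Every subsequence has a further subsequence with the limit stated in \eqref{weak}, and this proves \eqref{weak}.

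\emph{Step 2: the passage from $m$ to $m+1$.} Suppose that either $m=0$ and $f\in\cS$, or $m\ge1$ and $c^m(f)=0$. In both cases $Y_j$ is bounded, and
\[
|c_j|\le C\sum_{l\ge j}(X_l+\eps_lY_l)\qquad\text{for }j\ge j_0 .
\]
Take $\omega_j=e^{\delta\min\{j,J'\}}$. Again $\Sigma<\infty$. These weights are nondecreasing, so
\[
\omega_j|c_j|\le C\sum_le^{\delta l}X_l+C\,\Sigma\sum_{l\ge j_0}\eps_l .
\]
By \eqref{star}, $\Sigma$ is bounded independently of $J'$. Thus $Y_j=O(e^{-\delta j})$. Since $\Theta_j^{-1}\le e^{2\delta j}$, this gives \eqref{apriori} for $m+1$. The case $m=0$ starts the induction.
\end{proof}

We now show that none of the functionals $c^m$ vanishes identically, with control in $k$.

\begin{lem}\label{source}
For all $m\ge1$ and $k\in\bbZ$ there is $e_m\in\cS_m\cap\cD$ with $c^m(e_m)=1$. It is supported where $|t|<\mu$ and $n\le C\kk^2$, and each derivative of its entries is bounded uniformly in $k$.
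\end{lem}

\begin{proof}
Choose an $m$-dimensional subspace of $C_0^\infty((0,1)\times(-\mu,\mu))$ on which the moments
\[
M_l(\varphi)=\iint\varphi\;\overline{e^{l\nu(x-it)}}\,dx\,dt,\qquad 1\le l\le m,
\]
are coordinates. Norm it by $|\varphi|=\max_l|M_l(\varphi)|$. For a large integer $q$ put $j=\lceil2q+2\log\kk\rceil$ and $f=\varphi^{\la j\ra}$.

Suppose that $f\in\cS_l$ for some $l\le m$. We apply Proposition \ref{main} at order $l$, with $J=j-q$. By \eqref{bound}, all the normalized sizes $Y$ are at most $C\Theta_j^{-l}|\varphi|$. Also
\[
|c_J|\le C\Theta_J^{-l}|\varphi|\le Ce^{-cq}\Theta_j^{-l}|\varphi| .
\]
The factors $n^{-ik/2}$ cancel in $\la f,h\ra$, and $\Theta_j^l\la f,h\ra$ is, up to $o(1)|\varphi|$, a Riemann sum for $M_l(\varphi)$. Hence \eqref{formula} gives
\[
\Theta_j^l\,c^l(f)=M_l(\varphi)+o(1)|\varphi|\qquad\text{as }q\to\infty,
\]
uniformly in $k$. Fix $q$ so that the error is at most $\frac12|\varphi|$ for all $l\le m$.

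The space $\cS_m$ has codimension at most $m-1$ in $\cS$. So there is $\varphi$ with $|\varphi|=1$ and $f\in\cS_m$. Then $|M_l(\varphi)|\le\frac12$ for $l<m$. Consequently $|M_m(\varphi)|=1$ and $|c^m(f)|\ge\frac12$. We take $e_m=f/c^m(f)$.
\end{proof}

For $f\in\cS$ we define recursively
\[
r_0f=f,\qquad \gamma_m(f)=c^m(r_{m-1}f),\qquad r_mf=r_{m-1}f-\gamma_m(f)\,e_m .
\]
Then $r_mf\in\cS_{m+1}$. Moreover, $f\in\cS_m$ if and only if $\gamma_1(f)=\dots=\gamma_{m-1}(f)=0$, and in that case $\gamma_m(f)=c^m(f)$.

\begin{prop}\label{sing}
For each $k$ there are sequences $u^m$, $m\in\bbZ\setminus\{0\}$, such that
\begin{equation}\label{um}
Tu^m=0,\qquad \|u^m\|_j\le C\kk^C\Theta_j^m,\qquad \Theta_j^{-m}(u^m)^{[j]}\wto e^{-m\nu(x-it)} .
\end{equation}
For $f\in\cS$, $m\ge1$ and $M\ge0$ we have $\gamma_m(f)=\la f,u^{-m}\ra$ and
\begin{gather}
a(f)=\sum_{m=1}^M\kappa_m\la f,u^{-m}\ra\,u^m+a(r_Mf),\label{expa}\\
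\|a(r_Mf)\|_j\le C\kk^C[f]_l\,\Theta_j^l\qquad\text{for }l=\max\{M,1\}\text{ and }l=M+1 .\label{rema}
\end{gather}
\end{prop}

\begin{proof}
For $m\ge1$ put $u^m=\kappa_m^{-1}a(e_m)$. By Lemma \ref{source}, $[e_m]_l\le C\kk^C$ for all $l$. So \eqref{um} follows from Proposition \ref{main}. By induction, \eqref{bound} gives
\[
|\gamma_m(f)|\le C\kk^C[f]_m,\qquad [r_Mf]_l\le C\kk^C[f]_l\quad\text{for }l\ge M .
\]
The second estimate and \eqref{bound} prove \eqref{rema}. The first estimate and the Riesz theorem, applied on each block $e^j\le n<e^{j+1}$, show that $\gamma_m(f)=\la f,u^{-m}\ra$ for a sequence with $\|u^{-m}\|_j\le C\kk^C\Theta_j^{-m}$. Formula \eqref{expa} then holds by linearity.

If $f=T^*p$ with $p\in\cD$, then $a=0$ and $\psi=p$. In this case all the fluxes vanish for large $j$, so $\gamma_m(f)=0$ for every $m$. This says that $Tu^{-m}=0$.

It remains to find the weak limit of $u^{-m}$. Fix $k$ and $\varphi\in C_0^\infty(\bS)$. Put $f=\varphi^{\la j\ra}$ and $\tilde f=r_{m-1}f$, and let $j\to\infty$. Since $\gamma_l(f)=O(\Theta_j^{-l})$, we have
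\[
[\tilde f]_m=O(\Theta_j^{-m}),\qquad \|\tilde f\|+[\tilde f-f]_m=O(\Theta_j^{1-m}).
\]
Let $Y_l$ refer to $\tilde f$. The numbers $\Theta_j^mY_l$ are uniformly bounded, by \eqref{bound}. They tend to $0$ for each fixed $l$, because $y_l\le C\|\tilde f\|$. We apply \eqref{formula} to $\tilde f$ with $J=j_0$. Dominated convergence gives
\[
\Theta_j^m\la f,u^{-m}\ra=\Theta_j^m\la f,h\ra+o(1)\longrightarrow\iint\varphi\;\overline{e^{m\nu(x-it)}}\,dx\,dt .
\]
This is the last assertion of \eqref{um} for the index $-m$.
\end{proof}

\section{Back to the worm domain}

We define $U_{m,k}$ to be the holomorphic function of mode $k$ whose coefficient sequence is $u^m$. The next lemma turns information on coefficients into information on functions.

\begin{lem}\label{abel}
Let $U$ be holomorphic of mode $k$. Suppose that its coefficient sequence satisfies $\|u\|_j\le\mathcal B\,\Theta_j^m$ for some real number $m$. Let $N\ge0$ be an integer with $N+1>m\nu$.
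\begin{itemize}
\item[(i)] If $0\le s<m\nu$, then $\|U\|_{W^s}\le C\kk^C\mathcal B$.
\item[(ii)] If $z\in\cW$, $|t|\le\mu'<\mu$ and $|z_1|\le1$, then
\[
|\p_{z_1}^NU(z)|\le C\kk^C\mathcal B\,|z_1|^{-N-1}\Theta(|z_1|)^m .
\]
\item[(iii)] If $\Theta_j^{-m}u^{[j]}\wto\alpha e^{-m\nu(x-it)}$ and $\sigma=m\nu+ik/2$, then as $z\to\cA$
\[
(-\p_{z_1})^NU(z)=\Lambda(|z_1|)^mE_{\sigma-N-1}(z)\,z_2^{k-1}\big(\alpha\,\Gamma(N+1-\sigma)+o(1)\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) In the coordinate $v$, the distance to the boundary is comparable to $R^2(1-|v|^2)$, and $\p_{z_1}=-e^{-it}R^{-1}\p_v$. The operator $z_2\p_{z_2}$ multiplies $U$ by $k-1$. We use \eqref{JK} with derivatives of order at most $q$, where $q>2s$, so that only nonnegative powers of $R$ occur. The powers of $v$ are orthogonal for radial weights, and we obtain
\[
\|U\|_{W^s}^2\le C\kk^{2q}\sum_nn^{2s-1}\int_I|u_n|^2dt\le C\kk^{2q}\mathcal B^2\sum_je^{2sj}\Theta_j^{2m}.
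\]
The last series converges by Lemma \ref{basic}(i).

(ii) Write $U=z_2^{k-1}F$ and $z_1e^{-it}=re^{i\theta}$, so that $2\cos\theta>r$. Let $d=c_0/\kk$, where $c_0>0$ is small and $2c_0<\mu-\mu'$. Let $I_z=t+[d,2d]$ if $\theta\ge0$, and $I_z=t-[d,2d]$ if $\theta<0$. For $\tau\in I_z$ put $\zeta=z_1e^{-i\tau}$. Considering separately the cases $|\theta|\ge\pi/4$ and $|\theta|<\pi/4$, we see that
\[
1-|1-\zeta|^2=r\big(2\cos(\theta+t-\tau)-r\big)\ge c\,rd .
\]
The point $z_1$ stays in the fiber as the parameter moves from $t$ to $\tau$, and $\p_tF=0$. Hence \eqref{taylor} gives
\begin{equation}\label{avg}
(-\p_{z_1})^NU(z)=\frac{z_2^{k-1}}d\int_{I_z}e^{-k\tau/2-i(N+1)\tau}\sum_{n>N}\frac{(n-1)!}{(n-1-N)!}\,u_n(\tau)(1-\zeta)^{n-1-N}d\tau .
\end{equation}
On $I_z$ we have $|z_2^{k-1}e^{-k\tau/2}|\le C$. By the Cauchy--Schwarz inequality, the block $e^j\le n<e^{j+1}$ contributes at most
\[
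Cd^{-1/2}\mathcal B\,\Theta_j^m\,e^{(N+1)j}\exp(-c\,d\,re^j).
\]
By Lemma \ref{basic}(i),
\[
\Theta_j^m\le C_\eps\Theta(r)^m(re^j)^{-m\nu}\max\{re^j,1/(re^j)\}^\eps .
\]
We choose $\eps<N+1-m\nu$ and sum over $j$.

(iii) Now $k$ is fixed. Let $j=\lfloor\log(1/r)\rfloor$. It is enough to consider sequences along which $t$ and $e^jz_1$ converge and $\theta$ has a fixed sign. By the estimate just proved, the indices with $|\log n-j|>q$ contribute to \eqref{avg} an arbitrarily small multiple of $r^{-N-1}\Theta(r)^m$, when $q$ is large. For the other indices, with $n=e^{j+x}$, we have uniformly
\[
\frac{(n-1)!}{(n-1-N)!}(1-\zeta)^{n-1-N}=e^{Nj}\big(e^{Nx}\exp(-e^xe^j\zeta)+o(1)\big).
\]
By weak convergence, we may therefore replace the sum in \eqref{avg} by
\begin{multline*}
\alpha\,\Theta_j^m\,e^{(N+1-ik/2)j}e^{im\nu\tau}\int_\bbR e^{(N+1-\sigma)x}\exp(-e^xe^j\zeta)\,dx\\
=\alpha\,\Lambda(e^{-j})^me^{im\nu\tau}\,\Gamma(N+1-\sigma)\,\zeta^{\sigma-N-1},
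\end{multline*}
at the cost of an error $o(r^{-N-1}\Theta(r)^m)$. Since $\log\zeta+i\tau=L(z)$, the integrand in \eqref{avg} becomes
\[
\alpha\,\Lambda(e^{-j})^m\,\Gamma(N+1-\sigma)\,E_{\sigma-N-1}(z),
\]
which does not depend on $\tau$. It remains to note that $\Lambda(e^{-j})/\Lambda(r)\to1$, and that $|E_{\sigma-N-1}z_2^{k-1}|$ is comparable to $r^{m\nu-N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{rapid}, $[f^{(k)}]_m$ is rapidly decreasing in $k$, for each $m$. By \eqref{pair} and Proposition \ref{sing},
\[
(f,U_{-m,k})=\pi^2\gamma_m(f^{(k)}),
\]
and this is rapidly decreasing as well. We apply \eqref{expa} and \eqref{rema} to $f^{(k)}$, use Lemma \ref{abel}(i), and sum over $k$. This proves \eqref{expPf}. It also shows that the $m$-th series converges in $W^s$ for $s<m\nu$. If all the pairings vanish, then $\cP f$ lies in every $W^s$ and is smooth on $\overline\cW$.

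Otherwise let $m$ be as in (ii). Then $\cP f\in W^s$ for $s<m\nu$, and $f^{(k)}\in\cS_m$ for every $k$. By Proposition \ref{main}, Lemma \ref{abel}(iii) applies to each mode of $\cP f$, with $\alpha=\kappa_m\gamma_m(f^{(k)})$. Lemma \ref{abel}(ii) and \eqref{bound} allow us to sum over $k$ by dominated convergence. We obtain the asymptotic formula in (ii), with
\[
G(\zeta)=\kappa_m\sum_{k\in\bbZ}\Gamma\Big(N+1-m\nu-\frac{ik}2\Big)\gamma_m(f^{(k)})\,\zeta^k .
\]
By Stirling's formula, the modulus of the gamma factor is comparable to $\kk^{N+1/2-m\nu}e^{-\pi|k|/4}$. Hence $G$ is holomorphic on $\bA$ and smooth on $\overline\bA$, and $G\not\equiv0$.

Take $N>m\nu$, and choose an open disc, relatively compact in $\bA$, on which $|G|\ge c$. Consider the points with $|t|<\mu/2$, with $r=|z_1|$ small, and with $Z(z)$ in this disc. Their distance to $\p\cW$ is comparable to $r$. Recall that $|Z|=e^{-\theta/2}$, and note that $\arg Z=\arg z_2+\frac12\log r$. So for each $r$ these points fill a set of fixed measure in the remaining variables. Consequently
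\[
\int_\cW\operatorname{dist}(\cdot,\p\cW)^{2(N-m\nu)}|\p_{z_1}^N\cP f|^2\,dV\ge c\int_0^c\Lambda(r)^{2m}\frac{dr}r=\infty .
\]
By \eqref{JK}, $\cP f\notin W^{m\nu}$. This completes the proof of (i) and (ii).

For (iii), let $f_k$ be the function of mode $k$ defined by \eqref{taylor} from the sequence $e_m$ of Lemma \ref{source}. It is smooth on $\overline\cW$, and each of its $C^q$ norms grows at most polynomially in $k$. Given $G=\sum_kG_k\zeta^k$, the sequence $G_ke^{\pi|k|/4}$ is rapidly decreasing. Hence
\[
f=\sum_k\frac{G_k}{\kappa_m\,\Gamma(N+1-m\nu-ik/2)}\,f_k
\]
belongs to $C^\infty(\overline\cW)$, and it gives rise to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Part (i) follows from \eqref{um} and Lemma \ref{abel}(iii). For (ii), let $f\in C_0^\infty(\cW)$ be radial about $w$, supported in a small ball, and of integral $1$. The mean value property gives $\cP f=K(\cdot,w)$ and $(f,U_{-m,k})=\overline{U_{-m,k}(w)}$. So (ii) is a special case of \eqref{expPf}.
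\end{proof}

Since $U_{-1,0}\not\equiv0$, the same choice of $f$ in Theorem \ref{T3}(ii) proves the assertion on $K(\cdot,w)$ made after that theorem.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $t_w=\log|w_2|^2$. By hypothesis, $\arg(w_1e^{-it_w})$ stays in a compact subset of $(-\frac\pi2,\frac\pi2)$. So there is a fixed $d>0$ such that, once $|w_1|$ is small,
\[
|\tau|<\mu\quad\text{and}\quad|1-w_1e^{-i\tau}|\le e^{-c|w_1|}\qquad\text{whenever }|\tau-t_w|\le2d .
\]
Let $I_w=t_w+[d,2d]$ if $k\ge0$, and $I_w=t_w-[d,2d]$ if $k<0$. Define a sequence $f^w$ by
\[
\overline{f^w_n(\tau)}=\frac nd\,\mathbf 1_{I_w}(\tau)\,w_2^{k-1}e^{-k\tau/2-i\tau}(1-w_1e^{-i\tau})^{n-1}.
\]
By \eqref{taylor}, $U(w)=\la u,f^w\ra$ for every holomorphic $U$ of mode $k$ with tempered coefficients. Hence $K(\cdot,w)^{(k)}=\pi^{-2}a(f^w)$ and $\la f^w,u^{-1}\ra=\overline{U_{-1,k}(w)}$. We have $|f_n^w|\le Ce^{-|k|d/2}\,n\,e^{-cn|w_1|}$, and so
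\begin{equation}\label{fw}
[f^w]_l\le Ce^{-|k|d/2}\,|w_1|^{-1}\Theta(|w_1|)^{-l}\qquad\text{for }l=1,2 .
\end{equation}

We apply \eqref{expa} with $M=1$. Choose a real number $l\in(1,2)$ with $l\nu<N+1$. A geometric mean of the two estimates in \eqref{rema}, together with \eqref{fw}, gives
\[
\|a(r_1f^w)\|_j\le C\kk^Ce^{-|k|d/2}\,|w_1|^{-1}\big(\Theta_j/\Theta(|w_1|)\big)^l .
\]
We use Lemma \ref{abel}(ii) and sum over $k$. The remainder in Theorem \ref{T1} then satisfies
\[
|\p_{z_1}^NK_1(z,w)|\le\frac{C}{|z_1|^{N+1}|w_1|}\Big(\frac{\Theta(|z_1|)}{\Theta(|w_1|)}\Big)^l .
\]
The prefactor in Theorem \ref{T2} has modulus comparable to the same expression with $l=1$. Since $z_1/w_1\to0$, we have $\Theta(|z_1|)/\Theta(|w_1|)\to0$, and so the remainder is negligible.

The main term is
\[
\frac{\nu^2}{\pi^3}\sum_k(-\p_{z_1})^NU_{1,k}(z)\,\overline{U_{-1,k}(w)} .
\]
Divide it by the prefactor. By Theorem \ref{T1}(i), the $k$-th term differs by $o(1)$ from the $k$-th term of $g_N(Z(z)\overline{Z(w)})$. Both terms are $O(e^{-c|k|})$: the first by Lemma \ref{abel}(ii), \eqref{um} and \eqref{fw}, and the second by Stirling's formula. Dominated convergence finishes the proof.
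\end{proof}

\section{Concluding Remarks}

Theorem \ref{T3} also describes the canonical solution of the $\bar\p$-equation. By Kohn's theorem \cite{Ko}, every $\bar\p$-closed $(0,1)$-form that is smooth on $\overline\cW$ equals $\bar\p f$ for some $f\in C^\infty(\overline\cW)$. The solution of minimal norm is $f-\cP f$. It is therefore either smooth, or it belongs to $W^s$ precisely for $s<m\nu$, for some integer $m\ge1$.

If $f$ is holomorphic and smooth on $\overline\cW$, then $\cP f=f$. By Theorem \ref{T3}(i), the nonzero holomorphic functions $U_{-m,k}$, $m\ge1$, are thus orthogonal to every such $f$.

The functions $U_{m,k}$ are not unique, and we have computed only their leading terms. The Sobolev expansions hold on all of $\cW$. The pointwise formulas, on the other hand, do not cover the two boundary circles of $\cA$, nor the range where $|z_1|$ and $|w_1|$ are comparable. It would be interesting to treat these cases, and to obtain the corresponding expansions for the higher-dimensional worm domains discussed in \cite[\S5]{KPS1}.

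\end{document}
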